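\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cyl}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ham}{\mathsf{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{H\'enon maps whose Julia sets have robustly maximal dimension}
\author{Claude}
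\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Julia set of the area-preserving complex H\'enon map
$(x,y)\mapsto(x^2+a-y,x)$ has Hausdorff dimension $4$ for every $a$ in a
complex neighbourhood of the parabolic parameter $a=1$. Open sets with the
same property accumulate on every non-persistent quadratic homoclinic tangency
of holomorphic area-preserving maps, and exist among automorphisms of K3
surfaces. The proof rests on an open class of maps which is invariant under a
near-parabolic renormalization.
\end{abstract}

\maketitle

\section{Introduction}

Parabolic implosion is a classical source of Julia sets of large dimension.
Shishikura \cite{Shi} used it to show that the Julia set of $z^2+c$ has
Hausdorff dimension $2$ for a residual set of parameters in the boundary of the
Mandelbrot set. Each gain in dimension costs a new perturbation, and the
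maximal value is reached through Baire's theorem. Some selection of parameters
is expected to be unavoidable: hyperbolic Julia sets have dimension less than
$2$, so the density of hyperbolicity would forbid open sets of quadratic
polynomials with Julia sets of maximal dimension.

Let now $f$ be a complex H\'enon map. We denote by $J^\pm$ its forward and
backward Julia sets, and by $J^*\subset J:=J^+\cap J^-$ the support of its
measure of maximal entropy, which is the closure of the saddle periodic points
\cite{BLS}. Bedford, Smillie, and Ueda \cite{BSU} developed the implosion
theory of semi-parabolic points. Astorg and Bianchi \cite{AB} established an
island property for the associated horn maps, and deduced that dissipative
semi-parabolic maps have perturbations for which $\dim_H J^+$ is arbitrarily
close to $4$. For real area-preserving maps, Gorodetski \cite{Gor} obtained
transitive sets of full dimension for residual subsets of some open sets of
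parameters, see also \cite{GK}. These results again select the parameter.

We show here that, in two complex variables, the maximal dimension can survive
all small perturbations within a natural family.

\begin{thm}\label{t:henon}
There exists $\delta>0$ such that, for every $a\in\C$ with $|a-1|<\delta$, the
H\'enon map $(x,y)\mapsto(x^2+a-y,x)$ satisfies
\[
\dim_H J^*=\dim_H J=\dim_H J^+=\dim_H J^-=4 .
\]
\end{thm}

The phenomenon is local. Let $g$ be a holomorphic map, defined on an open
subset of a complex surface and preserving a holomorphic area form. Its
\emph{hyperbolic dimension} $\hd(g)$ is the supremum of the Hausdorff
dimensions of its compactly supported ergodic probability measures with a
positive Lyapunov exponent. These measures are hyperbolic, so by Katok's
theorem \cite{Kat} the closure of the saddle points of an area-preserving
diffeomorphism $g$ has dimension at least $\hd(g)$. For $a=1$, the map of
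Theorem \ref{t:henon} is affinely conjugate to
\[
f_0(x,y):=(x+y+x^2,\ y+x^2).
\]

\begin{thm}\label{t:local}
Every holomorphic map $f$ from the unit ball of $\C^2$ to $\C^2$ which has
Jacobian $1$ and is uniformly close enough to $f_0$ satisfies $\hd(f)=4$.
\end{thm}

In particular, there are open sets as in Theorem \ref{t:henon} among the
H\'enon maps of Jacobian $1$ of any degree. We give two other consequences.

\begin{coro}\label{c:tangency}
Let $(f_\lambda)_{\lambda\in\D}$ be a holomorphic family of area-preserving
holomorphic diffeomorphisms of a complex surface. Assume that at $\lambda=0$ a
saddle periodic point has a quadratic homoclinic tangency which does not
persist. Then $0$ is in the closure of the interior of
$\{\lambda:\hd(f_\lambda)=4\}$.
\end{coro}

A smooth surface of degree $(2,2,2)$ in $(\mathbb P^1)^3$ is a K3 surface with
three natural involutions $s_1,s_2,s_3$, see \cite{Can}. Here the preservation
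of the area is automatic, and we obtain an open subset of the whole parameter
space.

\begin{coro}\label{c:k3}
There exist $n\geq1$ and a non-empty open set of smooth $(2,2,2)$-surfaces on
which the automorphism $(s_1s_2)^ns_1s_3$ has hyperbolic dimension $4$.
\end{coro}

The exact preservation of the area is essential in our proofs. We make no
claim about open sets of dissipative maps, nor about the volume of the Julia
sets above.

\medskip

Let us describe the main tool. Set $\cyl:=(\C/2\pi i\Z)\times\C$, with
coordinates $(\theta,I)$ and the flat metric. Let $\eta$ be the form
$I\,d\theta$ on $\cyl$, or $y\,dx$ on $\C^2$. A holomorphic map $g$ is
\emph{exact} if $g^*\eta-\eta$ is the differential of a single-valued
function. An example is the \emph{semistandard map}
\[
F(\theta,I):=(\theta+I+e^\theta,\ I+e^\theta).
\]

\begin{defi}\label{d:corridor}
Let $\Lambda,b\in\C$ satisfy $L:=\re\Lambda>0$ and $|b|\leq\sqrt L$. For
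$R\geq1$, set
\[
\sigma(\theta,I):=(-\theta-\Lambda-bI,\,-I)
\quad\text{and}\quad
U:=\{-3L/4<\re\theta<R,\ |I|<R\}.
\]
A \emph{corridor} of length $L$, size $R$, and precision $\eps$ is an exact map
$g\colon U\cup\sigma^{-1}(U)\to\cyl$ such that $g_1:=g$ and
$g_2:=\sigma g\sigma^{-1}$ are both $\eps$-close to $F$ on $U$. A sequence of
corridors is \emph{standard} if its lengths and sizes tend to infinity and its
precisions tend to $0$.
\end{defi}

Thus, a corridor is a twist map of a long cylinder which is closed at each end
by an approximate copy of $F$.

\begin{thm}\label{t:renorm}
There exists $\eps_0>0$ with the following property. Let $(g^{(j)})$ be either
\begin{enumerate}
\item a sequence of holomorphic maps of Jacobian $1$ on the unit ball,
converging uniformly to $f_0$; or
\item a sequence of corridors of size $1$, precision $\eps_0$, and lengths
$L_j\to\infty$.
\end{enumerate}
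Then there is a standard sequence of corridors $\tilde g^{(j)}$, defined for
large $j$, such that $\hd(\tilde g^{(j)})\leq\hd(g^{(j)})$. In the second case,
its lengths satisfy $\tilde L_j/L_j\to\infty$.
\end{thm}

The map $\tilde g^{(j)}$ is a renormalization of $g^{(j)}$ along a resonance of
large order $N$. Corridors play a role similar to that of the invariant class
of Inou and Shishikura \cite{IS}. In one variable, the multiplier has to be
adjusted at every step of the renormalization. Here, the rotation number is a
function of a phase variable, the energy. We can therefore choose an energy
level instead of a parameter, and every long corridor turns out to be
infinitely renormalizable.

The dimension comes from a simple count. An orbit can cross a corridor in about
$L^2$ ways, as both its travel time and its winding number can be chosen, while
a crossing expands distances only by a factor of order $L$. This gives
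horseshoes whose dimension tends to $4$ along every standard sequence.

Several ingredients come from the theory of real area-preserving maps. The
description of resonances by standard maps goes back to Chirikov \cite{Chi},
and renormalization by commuting pairs was developed by MacKay \cite{Mac}. The
use of the semistandard map, of time-energy coordinates, and of complex
separatrices is due to Lazutkin \cite{Laz} and Gelfreich \cite{Gel}. We need
that two splitting constants do not vanish. This is due to Suris \cite{Sur}
and Gelfreich--Sauzin \cite{GS}; we include a short version of the positivity
argument in our normalization.

\section{Corridors and their horseshoes}\label{s:corridors}

\subsection{The two ends of a corridor}
Throughout the paper we write $z:=e^\theta$ on $\cyl$.

\begin{lem}\label{l:ends}
Fix $R\geq1$. If $\eps$ is small and $L$ is large, then for every corridor
there are exact maps $W_1,W_2$, holomorphic in $(z,I)$ on
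$\{|z|<e^{-4},|I|<R-1/2\}$, such that in the coordinates $(\theta,I)$
\begin{enumerate}
\item $W_i=F+O(\eps)$;
\item $W_i(\theta,I)=(\theta+\omega_i(I),I)+O(z)$, where
$\omega_i(I)=I+O(\eps)$ and $\omega_2(I)=-\omega_1(-I)$;
\item $g_i=W_i+O(e^{-L/13})$ for $\re\theta>-2L/3$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $(\theta',I')=g_i(\theta,I)$. As $g_i$ is close to $F$, we can use
$(\theta,I')$ as variables for $1-3L/4<\re\theta<-3$ and $|I'|<R-1/4$. By
exactness, there is a single-valued generating function $S_i$ with
\[
dS_i=(I-I')\,d\theta+(\theta'-\theta)\,dI'=d(I'^2/2-z)+O(\eps).
\]
Expand $S_i$ in a Laurent series in $z$. By Cauchy's estimates, the negative
powers contribute $O(\eps e^{-L/12})$ to $dS_i$ on $\{\re\theta>-2L/3\}$. Let
$W_i$ be the map generated by the non-negative powers, and $\omega_i$ the
derivative of the term of degree $0$. Everything follows, except for the
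relation between $\omega_1$ and $\omega_2$.

Evaluating $\sigma g_1=g_2\sigma$ on $\{\re\theta=-L/2\}$ gives
$\omega_2(I)=-\omega_1(-I)+O(\sqrt L\,e^{-L/12})$ for $|I|<R-1/3$. We modify
the term of degree $0$ of $S_2$ so as to cancel this error.
\end{proof}

\subsection{The horn map of the semistandard map}
We have $F(z,I)=(ze^{I+z},I+z)$. This is an automorphism of $\C^2$, and each
point $(0,v)$ is fixed, with multipliers $1$ and $e^v$. Consider the points $x$
with $z\neq0$ whose orbit $(\theta_n,I_n)$ tends to some $(0,p)$ as
$n\to-\infty$ and to some $(0,-q)$ as $n\to+\infty$, with $\re p,\re q>0$. They
form an open set, on which the convergence is exponential and locally uniform.
Hence the limits
\[
(\varphi^-,p):=\lim_{n\to-\infty}(\theta_n-nI_n,I_n)
\quad\text{and}\quad
(\varphi^+,-q):=\lim_{n\to+\infty}(\theta_n-nI_n,I_n)
\]
are holomorphic and area-preserving. The passage from the first system of
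coordinates to the second is the analogue of a horn map. It has the following
non-degeneracy property.

\begin{lem}\label{l:horn}
There are two points $x_1,x_2$ at which $dp\wedge dq\neq0$, and such that
$q(x_1)=p(x_2)>0$ and $q(x_2)=p(x_1)>0$.
\end{lem}

\begin{proof}
If $z_0<0$ and $I_0\in\R$, the second difference of the sequence $\log|z_n|$ is
$-|z_n|$. This forces $\log|z_n|$ to tend linearly to $-\infty$ in both
directions, so $p$ and $q$ are defined and positive.

Assume that $dp\wedge dq$ vanishes at all these real points, hence near them.
Then the strong unstable manifold of some $(0,p)$ and the strong stable
manifold of some $(0,-q)$ share an open piece. We argue as Ushiki \cite{Ush}.
Both curves are injectively immersed copies of $\C$. In the Riemann surface of
germs of smooth curves of $\C^2$, their union is connected and strictly
contains a copy of $\C$. It is therefore a sphere immersed in $\C^2$, which is
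impossible. This gives $x_1$.

The orbits of $F$ are the solutions of
$\theta_{n+1}-2\theta_n+\theta_{n-1}=e^{\theta_n}$. Replacing $n$ by $-n$
defines a holomorphic involution which exchanges $p$ and $q$. We take for $x_2$
the image of $x_1$.
\end{proof}

\subsection{Horseshoes of large dimension}

\begin{prop}\label{p:horseshoe}
Along every standard sequence of corridors, $\hd$ tends to $4$.
\end{prop}

\begin{proof}
We drop the index of the sequence; the positive constants $c,C$ do not depend
on it. Fix $R$ such that the $F$-orbits of $x_1$ and $x_2$ lie in
$\{\re\theta<R-1,|I|<R-1\}$, and apply Lemma \ref{l:ends} with this $R$. Being
close to $F$, the maps $g_i$ are injective on the regions used below.

\medskip
\emph{Step 1: coordinates.}
Let $n_i^-$ and $n_i^+$ be the integer parts of $2L/(5p(x_i))$ and
$2L/(5q(x_i))$. For $x$ near $x_i$, with $g_i$-orbit $(\theta_n,I_n)$, let
$(\varphi_i^-,p_i)$ and $(\varphi_i^+,-q_i)$ be the values of
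\[
(\theta_n-n\omega_i(I_n),\,I_n)
\]
at $n=-n_i^-$ and at $n=n_i^+$. By Lemma \ref{l:ends} and induction, between
these times we have $-L/2<\re\theta_n\leq C-c|n|$, and the increments of the
displayed expression are $O\big((1+|n|)(e^{-c|n|}+e^{-L/13})\big)$. As
$g_i\to F$, the functions $\varphi_i^\pm,p_i,q_i$ converge to
$\varphi^\pm,p,q$, uniformly near $x_i$. We lift the $\varphi_i^\pm$ to bounded
functions with values in $\C$.

Fix a small $r>0$. By Lemma \ref{l:horn}, $(p_i,q_i)$ maps a neighbourhood of
$x_i$ biholomorphically onto the bidisk of radius $2r$ centred at
$(p(x_i),q(x_i))$. Let $\Bc_i$ correspond to the closed bidisk of radius $r$.
As $r$ is small, the charts $(p_i,q_i)$, $(\varphi_i^-,p_i)$, and
$(\varphi_i^+,q_i)$ are uniformly bi-Lipschitz on $\Bc_i$. Moreover, since
$\re\theta\to-\infty$ along the $F$-orbit of $x_i$, we have
\begin{equation}\label{e:wander}
g_i^n(\Bc_i)\cap\Bc_i=\emptyset
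\quad\text{for } -n_i^-\leq n\leq n_i^+,\ n\neq0 .
\end{equation}

\medskip
\emph{Step 2: crossings.}
Call $(k,m)\in\Z^2$ \emph{admissible} if $|(\Lambda+2\pi im)/k-q(x_1)|<r/2$.
There are at least $cL^2$ such pairs. Take $x$ and $x'$ in the two bidisks of
radius $2r$, with coordinates $(p,q)$ and $(p',q')$. We write the condition
$\sigma g^k(x)=x'$ as
$\sigma g_1^{k-n_2^-}(x)=g_2^{-n_2^-}(x')$.
Between the times $n_1^+$ and $k-n_2^-$, the orbit of $x$ stays in
$\{-2L/3<\re\theta<-L/3\}$. By Lemma \ref{l:ends}, the condition holds as soon
as
\begin{equation}\label{e:cross}
\begin{cases}
p'=q+O(e^{-L/20}),\\
k\omega_2(q)+bq-\Lambda-2\pi im=\varphi_1^+(x)+\varphi_2^-(x')+O(e^{-L/20}),
\end{cases}
\end{equation}
where the error terms are certain holomorphic functions of $(x,x')$. The map
$q\mapsto\omega_2(q)+bq/k$ tends to the identity. After division by $k$, the
system thus takes the form
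\[
(q,p')=(a_{k,m},a_{k,m})+O(1/L),
\qquad |a_{k,m}-q(x_1)|<r/2+o(1).
\]
The last error term is holomorphic as well, hence $O(1/L)$-Lipschitz on
$\Bc_1\times\Bc_2$. Crossings from $\Bc_2$ to $\Bc_1$ are treated in the same
way, with $\sigma^{-1}$ in place of $\sigma$.

Take a bi-infinite sequence of admissible pairs, alternately of the two kinds.
The corresponding equations define a contraction of
$\prod_{\Z}(\Bc_1\times\Bc_2)$ for the supremum metric. Its fixed point is an
orbit of $g$ performing the prescribed crossings. Its initial point depends
continuously on the sequence, and describes a compact set $X\subset\Bc_1$.

\medskip
\emph{Step 3: dimension.}
Two admissible values of $k$ differ by $O(rL)$. By \eqref{e:wander}, either
endpoint of a crossing determines $k$, and then $m$. So $X$ is homeomorphic to
the space of sequences. For a given pair $(k,m)$, \eqref{e:cross} shows that
$x\mapsto x'$ and its inverse are $CL$-Lipschitz. By compactness, there is
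$\rho>0$ such that two points of $X$ at distance less than $\rho(CL)^{-n}$ have
the same next $n$ and previous $n$ crossings.

Let $\nu$ be the measure on $X$ given by the uniform product measure. Sets of
diameter less than $\rho(CL)^{-n}$ have mass at most $(cL^2)^{-2n}$. Therefore
\[
\dim_H\nu\geq\frac{2\log(cL^2)}{\log(CL)}\longrightarrow4 .
\]
Spreading $\nu$ along the orbits gives an ergodic measure for $g$ with the same
dimension and with positive entropy. By Ruelle's inequality, it has a positive
exponent.
\end{proof}

\section{Preliminaries on parabolic germs}\label{s:germs}

\subsection{A difference equation}

\begin{lem}\label{l:diff}
Let $\Pi=\{|\re\tau-x|<a,\ y_0<\im\tau<y_1\}$, with $a\geq1$. There is a linear
operator $\Lc$ which associates to each bounded holomorphic function $e$ on
$\Pi$ a holomorphic function $u$ on $\Pi\cup(\Pi+1)$ with
\[
u(\tau+1)-u(\tau)=e(\tau)
\quad\text{and}\quad
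\|u\|_\infty\leq C(a+y_1-y_0)\|e\|_\infty .
\]
If $|x|,a\leq3$, $y_0\geq1$, $y_1=\infty$, and $|e|\leq|\tau|^{-m}$ with
$m\geq2$, the same holds with the bound $|u|\leq C_m|\tau|^{1-m}$.
\end{lem}

\begin{proof}
Let $\chi$ be a smooth function of $\re\tau$, equal to $0$ on the left of
$x-1/2$ and to $1$ on the right of $x+1/2$. The finite sum
\[
v(\tau):=\sum_{k\geq1}(\chi e)(\tau-k)-\sum_{k\geq0}((1-\chi)e)(\tau+k)
\]
solves the equation, and
$\bar\partial v=\sum_{k\in\Z}(e\,\bar\partial\chi)(\cdot+k)$ is periodic. Set
\[
u(\tau):=v(\tau)-\int\big(\cot\pi(\tau-s)+i\big)\,\bar\partial v(s)\,dA(s),
\]
where we integrate over $\{y_0<\im s<y_1\}/\Z$. The kernel is bounded away from
its poles and decays exponentially as $\im(\tau-s)\to+\infty$. Both estimates
follow.
\end{proof}

\subsection{Time-energy charts}
We consider two kinds of germs at the origin.
\begin{itemize}
\item[(P)] The germ $f_0$. We give the weights $2,3$ to $x,y$, and set
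$\Ham_0:=y^2/2-x^3/3$ and $\kappa:=6$.
\item[(S)] Germs in $(z,I)$ which are uniformly close to $F$ on a fixed bidisk,
with generating function $I^2/2-z$ plus terms of weight at least $3$. Here
$z,I$ have the weights $2,1$, and we set $\Ham_0:=I^2/2-z$ and $\kappa:=2$.
\end{itemize}
The orbit of the Hamiltonian flow of $\Ham_0$ with energy $H$ and a pole at the
time $\tau=0$ is denoted by $\psi_0(\tau,H)$. In the two cases, it is given by
\[
(x,y)=(6\wp(\tau),6\wp'(\tau))
\quad\text{and}\quad
(z,I)=\Big(\frac{H}{\sinh^2(v\tau/2)},\,-v\coth\frac{v\tau}2\Big),
\]
where $\wp'^2=4\wp^3+H/18$ and $v^2=2H$. The map $\psi_0$ is weighted
homogeneous, holomorphic when $\tau\neq0$ and $|H||\tau|^\kappa$ is small, and
it pulls back the area form to $d\tau\wedge dH$.

Composition with the germ is the identity plus an operator which increases the
weights. Its logarithm is therefore a formal vector field. This field preserves
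the area form and, in case (S), vanishes on $\{z=0\}$. Hence it has a formal
Hamiltonian, equal to $\Ham_0$ plus terms of higher weight. In case (S), its
part independent of $z$ is $\int_0^I\omega$, with $\omega$ as in
Lemma \ref{l:ends}. We keep this convergent part and truncate the rest at a
high weight, depending on a large integer $M$. We call $\Ham$ the resulting
function and $X_\Ham$ its Hamiltonian field.

\medskip

A \emph{chart} will be a holomorphic immersion. Our charts have a natural scale
$\varrho$, equal to $|\tau|$ here and to $N$ in Section \ref{s:renorm}. They
have Jacobian close to $1$ and are polynomially bounded on slightly larger
domains. By Cauchy's estimates, they are $O(\varrho^C)$-bi-Lipschitz on balls
of radius $\varrho^{-C}$, where $C$ does not depend on $M$. So an approximate
identity between charts, valid up to a high negative power of $\varrho$, can be
made exact by a unique nearby map. This is what we mean by reading a map in a
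chart. By uniqueness, readings in different charts are compatible.

\begin{lem}\label{l:chart}
There are $R_0,c_0>0$ and a chart $\psi$ on
$V:=\{\im\tau>R_0,\ |H|<c_0|\tau|^{-\kappa}\}$ such that $\Ham\circ\psi=H$,
$\partial_\tau\psi=X_\Ham\circ\psi$, and
\[
\psi(\tau,H)=\psi_0\big(\tau+O(\log|\tau|),\,H+O(|\tau|^{-\kappa-1})\big).
\]
In this chart, the germ reads $(\tau,H)\mapsto(\tau+1,H)+e(\tau,H)$, with
$|e|+|De|=O(|\tau|^{-M})$. In case \textup{(S)}, the estimates are uniform and
$\psi$ depends continuously on the germ.
\end{lem}

\begin{proof}
Consider $\psi_0(\tau_0,H_0)$ for $|\tau_0|$ large,
$|\arg\tau_0-\pi/2|<3\pi/4$, and $|H_0||\tau_0|^\kappa$ small. By homogeneity,
$H:=\Ham\circ\psi_0=H_0+O(|\tau_0|^{-\kappa-1})$. On a slightly smaller domain,
$(\tau_0,H)$ are thus coordinates, in which
$X_\Ham=a\,\partial_{\tau_0}$ with
$a=\partial H/\partial H_0=1+O(1/\tau_0)$. Integrating $d\tau_0/a$ at constant
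$H$, from a fixed value of $\tau_0$, gives a function
$\tau=\tau_0+O(\log|\tau_0|)$. This defines $\psi$. The time-one map of
$X_\Ham$ reads $(\tau+1,H)$, and agrees with the germ up to terms of high
weight. This gives the bound on $e$, and the bound on $De$ after shrinking the
domain.
\end{proof}

\subsection{The splitting constants}
For $R_1$ large, the contraction principle gives unique holomorphic solutions
$K^\pm(t)=(t,0)+O(|t|^{1-M})$ of
\[
K^-(t)=(t,0)+\sum_{k\geq1}e(K^-(t-k)),
\qquad
K^+(t)=(t,0)-\sum_{k\geq0}e(K^+(t+k)),
\]
on $\{\im t>R_1,\re t<3\}$ and $\{\im t>R_1,\re t>-3\}$, respectively. The germ
sends $K^\pm(t)$ to $K^\pm(t+1)$. Moreover, $K^\pm(t)$ is the only point whose
orbit $X_n$ stays in $V$ and satisfies $X_n-(t+n,0)\to0$ as $n\to\pm\infty$.

\begin{lem}\label{l:split}
There are constants $\Theta',\Theta$, depending continuously on the germ, such
that
\[
K^-(t)-K^+(t)=e^{2\pi it}\big((\Theta',\Theta)+O(|t|^{1-M})\big)
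\quad\text{for }|\re t|<3,
\]
uniformly in the germ.
\end{lem}

\begin{proof}
The difference $D:=K^--K^+$ satisfies $D(t+1)=(\id+A(t))D(t)$ for $-3<\re t<2$,
where the holomorphic matrix $A$ is an average of $De$, so that
$A=O(|t|^{-M})$. By Lemma \ref{l:diff}, for $R_1$ large the equation
$Y=\id+\Lc(AY)$ has a solution $Y=\id+O(|t|^{1-M})$. Then $Y^{-1}D$ is periodic
and tends to $0$ as $\im t\to+\infty$. We let $(\Theta',\Theta)$ be its first
Fourier coefficient. This vector is the uniform limit of $e^{-2\pi it}D(t)$,
which gives the continuity.
\end{proof}

The same constructions in the lower half-plane give a chart $\psi_*$ and
constants $\Theta_*',\Theta_*$, with $e^{-2\pi it}$ in place of $e^{2\pi it}$.

\begin{lem}[compare \cite{Sur,GS}]\label{l:nonzero}
For $f_0$ and for $F$, we have $\Theta\neq0$ and $\Theta_*\neq0$.
\end{lem}

\begin{proof}
As the maps are real, it is enough to consider $\Theta$. We use the following
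classical fact, see \cite{GS} and \cite{Laz,Gel}. The equations
\[
x(t+1)-2x(t)+x(t-1)=x(t)^2,
\qquad
\theta(t+1)-2\theta(t)+\theta(t-1)=e^{\theta(t)}
\]
have entire solutions, real on $\R$, with $x(t)=6t^{-2}+O(t^{-4})$ and
$\theta(t)=\log(2t^{-2})+O(t^{-2})$ as $t\to\infty$ in the sector
$|\arg t|\leq3\pi/4$. Let $w$ stand for $x$ or for $z=e^\theta$, so that
$w(t)=w_0t^{-2}+O(t^{-4})$ with $w_0>0$.

These solutions and their reflections under $t\mapsto-t$ parametrize orbits.
For $\im t$ large, and $\re t>-3$ or $\re t<3$ respectively, these orbits read
$(t+O(\log|t|),O(|t|^{-\kappa-1}))$ in the chart $\psi$. Summing their
increments, we see that they are of the form $K^\pm(s^\pm(t))$, where
$s^\pm(t)-t$ is holomorphic, periodic, and $O(\log|t|)$. Hence
$s^\pm(t)=t+c^\pm+O(e^{2\pi it})$. Here $K^\pm$ and Lemma \ref{l:split} are
extended to wider vertical strips by iteration. On the imaginary axis we have
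$w(t)-w(-t)=O(t^{-4})$, whereas
$\partial_\tau(w\circ\psi)\sim-2w_0\tau^{-3}$ along these orbits. So $c^+=c^-$.

Assume that $\Theta=0$. Lemma \ref{l:split} then gives
$w(t)-w(-t)=O(|t|^{-3}e^{-2\pi|t|})$ on $i\R$. It follows that the odd function
\[
\hat w(\zeta):=\frac1{2\pi i}\int_{i\R}e^{t\zeta}\big(w(t)-w(-t)\big)\,dt
\]
is holomorphic on $\{|\im\zeta|<2\pi\}$ and continuous on the closed strip. For
$\zeta>0$ the term $w(-t)$ does not contribute, so $w$ is the Laplace transform
of $\hat w$. Thus $\phi(\xi):=-i\hat w(i\xi)$ is real and continuous on
$[0,2\pi]$, and $\phi(\xi)\sim w_0\xi$ at $0$.

For $f_0$, the equation becomes $(2\cosh\zeta-2)\hat w=\hat w*\hat w$. By
analytic continuation,
\[
4\sin^2(\xi/2)\,\phi(\xi)=\int_0^\xi\phi(\xi-s)\phi(s)\,ds .
\]
At the first positive zero of the left hand side, which is at most $2\pi$, the
right hand side is positive. This is a contradiction.

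For $F$, we combine $w'=w\theta'$ with the derivative of the equation. We get
$\zeta\hat w=\hat w*\big(\zeta\hat w/(2\cosh\zeta-2)\big)$, that is,
\[
\xi\phi(\xi)=\int_0^\xi\phi(\xi-s)\,\frac{s\phi(s)}{4\sin^2(s/2)}\,ds
\quad\text{for }0<\xi<2\pi .
\]
As before, $\phi$ has no zero in $(0,2\pi)$. By Fatou's lemma, the integral
taken at $\xi=2\pi$ is at most $2\pi\phi(2\pi)$. Hence $\phi(2\pi)>0$. But then
this integral diverges at $s=2\pi$, again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:renorm}}\label{s:renorm}

\subsection{The geometry of the implosion}\label{ss:geometry}
We drop the index $j$. To the map $g$ we will attach an integer $N\to\infty$,
and we set $\ell:=\log N$. A quantity is \emph{negligible} if it is
$O(N^{C-M})$ for some $C$ independent of $M$. We fix $M$ large compared to the
finitely many such constants $C$ which occur.

In both cases of the theorem we will construct the following objects. First,
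an upper chart $\psi$ of a germ and a lower chart $\psi_*$ of a germ of the
same kind, seen as maps into the domain of $g$. The associated constants
$\Theta$ and $\Theta_*$ are bounded away from $0$. Second, a number $H_N$ with
$|H_N|\asymp N^{-\kappa}$, and holomorphic functions $T,B$ on a disk
$\D(H_N,c|H_N|)$. Setting $B_N:=B(H_N)$, they satisfy
\begin{equation}\label{e:periods}
\begin{gathered}
T(H_N)=N,\qquad T=O(N),\qquad |T'(H_N)|\asymp N^{\kappa+1},\\
B=O(N\ell^2),\qquad \im B_N\geq N/2,\qquad |\re B_N|\leq N/2+o(N).
\end{gathered}
\end{equation}
On $\Delta:=\D(H_N,N^{-\kappa}\ell^{-3})$, we then have $T=N+o(N)$ and
$B=B_N+o(N)$.

Fix a small $\gamma>0$, so that in particular
$4|H_N|(10\gamma N)^\kappa<c_0$. Let $Q$ be the rectangle
\[
\big\{|\re(\tau-B_N/2)|<5N/8,\ \ -N/8<\im\tau<\im B_N+N/8\big\}
\]
minus the closed $\gamma N$-neighbourhoods of the half-lines $-i\R_+$ and
$B_N+i\R_+$. It is simply connected. The third object is a chart $\Psi$ on
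$Q\times\Delta$ such that, up to negligible errors,
\begin{itemize}
\item[(a)] in the chart $\Psi$, the area form is $d\tau\wedge dH$ and $g$ is
$(\tau,H)\mapsto(\tau+1,H)$;
\item[(b)] $\Psi(\tau+T(H),H)=\Psi(\tau,H)$;
\item[(c)] $\Psi(\tau,H)=\psi(\tau,H)$ for $|\tau|<10\gamma N$, and
$\Psi(\tau,H)=\psi_*(\tau-B(H),H)$ for $|\tau-B(H)|<10\gamma N$;
\item[(d)] in the charts $\psi$ and $\psi_*$, restricted to
$|\tau|<10\gamma N$, the map $g$ coincides with the corresponding germ.
\end{itemize}
The identities are understood where both sides are defined.

\medskip
\emph{Case (1).}
Let $N$ tend to infinity so slowly that $g=f_0+O(e^{-N})$. The map $g$ is exact
since the ball is simply connected. Both germs are $f_0$. Rescale $x,y,\tau,H$
by $N^2,N^3,N^{-1},N^6$. Then $\Ham$ converges to $\Ham_0$ and, by
Lemma \ref{l:chart}, $\psi$ and $\psi_*$ converge to $\psi_0$.

Let $H_*$ be the energy for which the lattice of $\wp$ is $\Z+e^{i\pi/3}\Z$.
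For rescaled energies near $H_*$, we continue $\psi$ by the flow of $X_\Ham$.
Along any fixed rescaled path avoiding the poles, this continuation exists and
converges to $\psi_0$. The map $\psi_0$ is doubly periodic and immerses each
line $\{H=\text{const}\}$, minus the poles, in the level curve. The implicit
function theorem thus gives holomorphic functions $T$ and $B$ for which (b) and
(c) hold exactly, with
\[
T/N\to(H/H_*)^{-1/6}
\quad\text{and}\quad
B/N\to e^{i\pi/3}(H/H_*)^{-1/6}
\]
in the rescaled variable $H$. Hurwitz's theorem gives $H_N$, and
\eqref{e:periods} follows. We let $\Psi$ be the continuation of $\psi$ to
$Q\times\Delta$. On its image, $x=O(N^{-2})$ and $y=O(N^{-3})$, so $g$ is the
time-one map of $X_\Ham$ up to a negligible error. This gives (a), and (d) is
clear.

\medskip
\emph{Case (2).}
Let $N$ be the integer part of $e^{\sqrt L}$. Then $L\sim\ell^2$, and $e^{-cL}$
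is negligible for every $c>0$. The germs are the maps $W_1,W_2$ of
Lemma \ref{l:ends}. To put them in the form (S), we change $I$ by an affine map
so that $\omega_1(0)=0$ and $\omega_1'(0)=1$, we do the corresponding change at
the second end, and we translate $\theta$ at each end. These changes are
$O(\eps_0)$-close to the identity and preserve exactness. The map $\sigma$
keeps its form, with $b=O(\ell)$ and $\Lambda=L+O(\ell)$ modulo $2\pi i$. By
Lemmas \ref{l:split} and \ref{l:nonzero}, we can fix $\eps_0$ so that the
constants $\Theta$ of $W_1$ and $\Theta_*$ of $W_2$ stay away from $0$.

Let $I(H)$ be the solution of $\int_0^I\omega_1=H$ near $2\pi i/N$. Set
$\omega:=\omega_1(I(H))$ and $T:=2\pi i/\omega$, and define $H_N$ by
$T(H_N)=N$. As in Case (1), the upper chart of $W_1$ has a continuation
$\Psi_1$ along the flow, which converges to $\psi_0$ after rescaling. Now
$\psi_0(\tau,H)$ tends to $(0,v)$ as $\im\tau\to+\infty$. Near $(0,I(H))$, the
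level curve of $\Ham$ is a graph over $z$, on which $X_\Ham$ has a simple zero
with eigenvalue $\omega$. This one-dimensional field is linearizable, uniformly
after rescaling. Therefore $\Psi_1$ extends upwards indefinitely, is
$T$-periodic, and in the coordinates $(\theta,I)$ we have
\[
\Psi_1(\tau,H)=\Psi_0(\tau,H)+O(e^{\omega\tau})
\quad\text{for }\im\tau\geq N,
\qquad
\Psi_0(\tau,H):=(\omega\tau+c_1(H),\,I(H)).
\]
Similarly, the continuation of the lower chart of $W_2$ satisfies
\[
\Psi_2(\tau,H)=(-\omega\tau+c_2(H),\,-I(H))+O(e^{-\omega\tau})
\quad\text{for }\im\tau\leq-N .
\]
Here $|\re\tau|\leq2N$, and $c_1,c_2=O(\ell)$ are holomorphic on
$\D(H_N,c|H_N|)$. Set
\[
B:=-\big(\Lambda+bI(H)+c_1+c_2\big)/\omega .
\]
Then $2\pi\im B_N\sim NL$, and \eqref{e:periods} holds after adding a multiple
of $2\pi i$ to $\Lambda$. By the choice of $B$, the principal part of
$\sigma^{-1}\Psi_2(\tau-B,H)$ is $\Psi_0(\tau,H)$. We define
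\[
\Psi(\tau,H):=\Psi_1(\tau,H)+\sigma^{-1}\Psi_2(\tau-B(H),H)-\Psi_0(\tau,H).
\]
On the lower three fifths of $Q$, the difference $\Psi-\Psi_1$ is negligible
and $\re\theta>-2L/3$, so that $g-W_1$ is negligible too. The symmetric
statement holds on the upper three fifths. This gives (a)--(d), where $\psi_*$
is the lower chart of $W_2$ followed by $\sigma^{-1}$.

\subsection{The horn map}
Write $t_s(\tau,H):=(\tau+s,H)$ and $x_0:=(\re B_N-N)/2$. Consider the gate
\[
\Gamma:=\{|\re\tau-x_0|<N/10,\ \ -N/10<\im\tau<\im B_N+N/10\}\subset Q .
\]
We denote by $s\Delta$ the disk with the same centre as $\Delta$ and $s$ times
its radius.

\begin{lem}\label{l:fatou}
There is a chart $\Phi$ on $\Gamma\times\frac23\Delta$, differing negligibly
from $\Psi$, which pulls back the area form to $d\tau\wedge dH$ and satisfies
$g\circ\Phi=\Phi\circ t_1$.
\end{lem}

\begin{proof}
By (a), $g$ reads $t_1+e_N$ with $e_N$ negligible. The operator $\Lc$ of
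$\Gamma$ has norm $O(N^2)$. Hence $u\mapsto\Lc(e_N\circ(\id+u))$ is a
contraction of a ball of negligible radius in the space of bounded holomorphic
maps on $\Gamma\times\frac34\Delta$. If $u$ is its fixed point, the chart
$\Psi\circ(\id+u)$ conjugates $t_1$ to $g$. In this chart the area form is
$a\,d\tau\wedge dH$, where $a$ is periodic in $\tau$ and $a-1$ is negligible.
It remains to replace $H$ by $H_N+\int_{H_N}^Ha\,dH$, a change which commutes
with $t_1$.
\end{proof}

Define $h$ by $e^{-2\pi h}=N^{-\kappa}\ell^{-4}$, and set
\[
\mathcal S:=\big\{H\in\tfrac12\Delta,\ \ h-1<\im\tau<\im B(H)-h+1\big\}.
\]

\begin{lem}\label{l:passage}
There are holomorphic functions $\alpha,\beta$ on $\mathcal S$, of period $1$
in $\tau$, such that the map
\[
\Rc(\tau,H):=\big(\tau+\alpha+N-T(H+\beta),\ H+\beta\big)
\]
satisfies
\begin{equation}\label{e:return}
g^n\circ\Phi=\Phi\circ t_{n-N}\circ\Rc
\quad\text{for }|\re\tau-x_0|<2\text{ and }|n-N|\leq N/20 .
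\end{equation}
Setting $\alpha_*:=\alpha-B(H+\beta)+B(H)$, we have
\begin{align*}
(\alpha,\beta)&=(\Theta',\Theta)\,e^{2\pi i\tau}+O(N^{-\kappa}\ell^{-5})
&&\text{if }\im(\tau-B(H))\leq-2\gamma N,\\
(\alpha_*,\beta)&=(\Theta_*',\Theta_*)\,e^{-2\pi i(\tau-B(H))}
+O(N^{-\kappa}\ell^{-5})
&&\text{if }\im\tau\geq2\gamma N .
\end{align*}
Where both conditions hold, $\alpha$ and $\beta$ are negligible.
\end{lem}

\begin{proof}
We follow the orbit of $\Phi(\tau,H)$ in the charts. If both conditions hold,
it crosses $Q$ horizontally. By (a), each step is $t_1$ up to a negligible
error.

Assume that $\im\tau<2\gamma N$. Choose $t\in\tau+\Z$ with $|\re t|\leq1$, and
let $n_0$ be the integer part of $4\gamma N$. The orbit arrives at $(t-n_0,H)$,
up to a negligible error. Using (c) and (d), we read its next $2n_0$ steps in
the chart $\psi$, as $X_{-n_0},\dots,X_{n_0}$. Since $\im t\geq h-1$, we have
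$\sum_n|t+n|^{-M}=O(\ell^{1-M})$. The bound on $De$ in Lemma \ref{l:chart} and
Gronwall's inequality give
\[
X_n-K^-(t+n)=(0,H)+O(N^{-\kappa}\ell^{-5})
\quad\text{for }-n_0\leq n\leq0 .
\]
By Lemma \ref{l:split}, $K^-(t)-K^+(t)=O(N^{-\kappa}\ell^{-4})$. The same
argument then gives
\[
X_n-K^+(t+n)=(0,H)+K^-(t)-K^+(t)+O(N^{-\kappa}\ell^{-5})
\quad\text{for }0\leq n\leq n_0 .
\]
By the choice of $\gamma$, these estimates also show inductively that the $X_n$
stay in $V$. Hence
\[
X_{n_0}=(t+n_0,H)+(\Theta',\Theta)\,e^{2\pi i\tau}+O(N^{-\kappa}\ell^{-5}).
\]
The energy is still in $\frac35\Delta$, so we can return to the chart $\Psi$.

If $\im(\tau-B(H))>-2\gamma N$, we argue in the same way with $\psi_*$, in the
coordinates $(\tau-B(H),H)$. The resulting jump in $\tau$ is $o(N)$, so the
orbit comes back to $Q$.

In all cases, at the time $n$ the orbit is at $(\tau+n+\alpha,H+\beta)$ in the
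chart $\Psi$, with $\alpha,\beta$ as stated. Since $T=N+o(N)$, (b) brings this
point back to the gate, where we read it in the chart $\Phi$. This changes
$\alpha$ and $\beta$ negligibly and gives \eqref{e:return}. The readings of $g$
are compatible, so the result does not depend on the times at which we switch
charts. It is therefore holomorphic. It commutes with $t_1$, because
$\Phi(\tau+1,H)$ is the next point of the same orbit.
\end{proof}

\subsection{End of the proof}
We first show that $\Rc$ is close to $F$ at both ends. Fix $H$ and expand
$\beta=\sum\beta_ke^{2\pi ik\tau}$. On the line $\im\tau=h$,
Lemma \ref{l:passage} gives $\beta_1=\Theta+O(1/\ell)$, and
$\beta_k=O(\ell^{-1}e^{2\pi(k-1)h})$ for $k\geq2$. The line
$\im\tau=\im B(H)-h$ gives the symmetric bounds for $k<0$, and a line in the
middle shows that $\beta_0$ is negligible. Hence, for
$h+1\leq\im\tau\leq\im B(H)-h-1$,
\begin{equation}\label{e:beta}
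\beta=(\Theta+o(1))\,e^{2\pi i\tau}
+(\Theta_*+o(1))\,e^{-2\pi i(\tau-B(H))}+o(N^{-\kappa-1}).
\end{equation}
Set $\mu:=-2\pi iT'(H_N)$, so that $|\mu|\asymp N^{\kappa+1}$. We now let
$(\theta,I)$ denote the new coordinates
\[
\theta:=2\pi i\tau+\log(\mu\Theta),\qquad I:=\mu(H-H_N),
\]
in which $\Rc$ induces a map $\tilde g$ on a part of $\cyl$. Define
$\tilde\Lambda$ and $\tilde b$ by
\[
e^{-\tilde\Lambda}:=-\mu^2\Theta\Theta_*e^{2\pi iB_N},
\qquad
\tilde b:=B'(H_N)/T'(H_N).
\]
By \eqref{e:periods}, $\tilde L:=\re\tilde\Lambda=2\pi\im B_N+O(\ell)\geq N$ and
$\tilde b=O(\ell^2)$. In particular $|\tilde b|^2\leq\tilde L$, and in Case (2)
we have $\tilde L\sim NL$. For bounded $I$, Cauchy's estimates give
\[
2\pi i(N-T(H))=I+o(1)
\quad\text{and}\quad
2\pi iB(H)=2\pi iB_N-\tilde bI+o(1).
\]
Fix $R$, and let $\tilde U$ and $\tilde\sigma$ be as in
Definition \ref{d:corridor}. Write $(\theta_2,I_2)=\tilde\sigma(\theta,I)$. Then
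\[
e^{\theta_2}=-(1+o(1))\,\mu\Theta_*e^{-2\pi i(\tau-B(H))} .
\]
Since $|\mu|e^{-2\pi h}\to\infty$, the estimate \eqref{e:beta} is valid on
$\tilde U\cup\tilde\sigma^{-1}(\tilde U)$. Denoting images by primes, it becomes
\[
I'=I+e^\theta-e^{\theta_2}+o(1).
\]
On $\tilde U$, both $e^{\theta_2}$ and $\alpha$ tend to $0$, so
$\theta'=\theta+I'+o(1)$. On $\tilde\sigma^{-1}(\tilde U)$, both $e^\theta$ and
$\alpha_*$ tend to $0$. As $\tau-B(H)$ increases by $\alpha_*+N-T(H+\beta)$, we
get there $\theta_2'=\theta_2+I_2'+o(1)$ and $I_2'=I_2+e^{\theta_2}+o(1)$. So
$\tilde g$ and $\tilde\sigma\tilde g\tilde\sigma^{-1}$ are $o(1)$-close to $F$
on $\tilde U$. This remains true if $R$ tends to infinity slowly enough.

\medskip

Next, we check that $\tilde g$ is exact. Write $g^*\eta-\eta=dS$ and, on the
simply connected gate, $\Phi^*\eta=H\,d\tau+dP$. As
$g\circ\Phi=\Phi\circ t_1$, the function $E:=S\circ\Phi-P\circ t_1+P$ is
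constant. By \eqref{e:return},
\[
\Rc^*(H\,d\tau)-H\,d\tau=d\tilde S,
\qquad
\tilde S:=\sum_{k=0}^{N-1}S\circ g^k\circ\Phi+P-P\circ\Rc .
\]
We find $\tilde S\circ t_1-\tilde S=E\circ\Rc-E=0$, so $\tilde S$ is periodic.
The form $\Rc^*d\tau-d\tau$ also has a periodic primitive. Hence $\tilde g$ is
exact, and we have obtained a standard sequence of corridors.

\medskip

Finally, let $\nu$ be a compactly supported ergodic measure for $\tilde g$ with
a positive exponent. Identify the cylinder with the strip
$\{0\leq\re\tau-x_0<1\}$. By \eqref{e:return}, there is a bounded positive
measurable function $n(X)$ such that $g^{n(X)}\Phi(X)=\Phi(\tilde gX)$. The
finite measure
\[
\sum_{k\geq0}(g^k\circ\Phi)_*\big(\nu|_{\{n>k\}}\big)
\]
is then $g$-invariant, ergodic, and compactly supported. Since $\Phi$ is a local
biholomorphism, it has a positive exponent and its dimension is at least that
of $\nu$. Therefore $\hd(\tilde g)\leq\hd(g)$. This completes the proof of
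Theorem \ref{t:renorm}.\qed

\section{Maximal dimension and Theorems \ref{t:henon} and \ref{t:local}}

\subsection{Infinite renormalization}

\begin{prop}\label{p:all}
There exists $L_0$ such that every corridor $g$ of size $1$, precision
$\eps_0$, and length at least $L_0$ satisfies $\hd(g)=4$.
\end{prop}

\begin{proof}
If $L_0$ is large enough, then for every such $g$, of length $L$, there is a
corridor $\tilde g$ of size $1$, precision $\eps_0$, and length at least $2L$,
with $\hd(\tilde g)\leq\hd(g)$. Indeed, a sequence of counterexamples with
$L\to\infty$ would contradict Theorem \ref{t:renorm}(2).

Iterating, we obtain from a single $g$ a sequence of corridors whose lengths
tend to infinity and whose hyperbolic dimensions are at most $\hd(g)$. Applying
Theorem \ref{t:renorm}(2) once more, we can take this sequence to be standard.
We conclude by Proposition \ref{p:horseshoe}.
\end{proof}

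\begin{rem}
The standard map $(x,y)\mapsto(x+y+k\sin x,\,y+k\sin x)$ restricts to a
corridor in the coordinates $\theta=ix+\log(k/2)$, $I=iy$, with
$e^{-\Lambda}=k^2/4$ and $b=0$. It thus has hyperbolic dimension $4$ for every
small enough $k\in\C^*$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{t:local}]
Otherwise, there are maps $g^{(j)}\to f_0$ of Jacobian $1$ with
$\hd(g^{(j)})<4$. By Theorem \ref{t:renorm}(1), there is a standard sequence of
corridors with hyperbolic dimensions less than $4$. This contradicts
Proposition \ref{p:all}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:henon}]
In the coordinates $(x-1,x-y)$, the H\'enon map becomes $f_0+(a-1,a-1)$. By
Theorem \ref{t:local}, the closure of its saddle points has dimension $4$ when
$a$ is close to $1$. This closure is $J^*$, which is contained in $J$ and in
$J^\pm$.
\end{proof}

\subsection{Homoclinic tangencies and K3 surfaces}
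Both corollaries rely on the same observation. Assume that, for every $c\in\C$,
there are parameters $\lambda_n\to0$ at which some rescaled iterates converge
locally uniformly to a quadratic H\'enon map of Jacobian $1$, in which $c$ only
enters as a free constant term. We can choose $c$ so that the limit is affinely
conjugate to $f_0$. By Theorem \ref{t:local}, for large $n$ we then have
$\hd=4$ on a whole neighbourhood of $\lambda_n$.

\begin{proof}[Proof of Corollary \ref{c:tangency}]
We recall the classical rescaling, see \cite{MR} for the real case. Passing to
an iterate, we assume that the saddle is fixed. Moser's normal form \cite{Mos},
whose proof applies to holomorphic families, gives area-preserving coordinates
in which
\[
f_\lambda(x,y)=\big(x\,\Upsilon(xy),\ y/\Upsilon(xy)\big),
\qquad u:=\Upsilon(0),\quad|u|>1 .
\]
Let $G(x_0+\xi,y)=(X,Y)(\xi,y)$ be the iterate of $f_\lambda$ which follows the
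tangency, from the unstable axis to the stable one. We choose $x_0(\lambda)$ so
that $X(\xi,0)=m(\lambda)+a_1\xi^2+O(\xi^3)$, and set $y_0:=Y(0,0)$. By
assumption, $a_1\neq0$, $m(0)=0$, and $m\not\equiv0$.

Define $X_n,y_n=O(|u|^{-n})$ by $f_\lambda^n(X_n,y_0)=(x_0,y_n)$. Hurwitz's
theorem gives $\lambda_n\to0$ such that $X(0,y_n)=X_n+cu^{-2n}$. Put
$\xi=u^{-n}s$ and $y=y_n+u^{-2n}r$. For bounded $(s,r)$, the factor
$\Upsilon(XY)^n$ is equivalent to $u^n$, and its relative variation is
$O(n|u|^{-2n})$. Taylor's formula shows that $f_{\lambda_n}^n\circ G$ converges
to
\[
(s,r)\mapsto(c+a_1s^2+a_2s+a_3r,\ a_4s+a_5),
\]
where the $a_i$ do not depend on $c$ and $a_3a_4=-1$. The observation above
applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:k3}]
Write the surface as $A_2z^2+A_1z+A_0=0$, where the $A_i$ have bidegree $(2,2)$
in $(x,y)$, and let $s_3$ be the involution which changes $z$. Each $s_i$
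changes the sign of the area form $\Omega$. Choose $A_0$ so that the fibre
$E=\{z=0\}$ is smooth. On each smooth fibre of $z$, the map $s_1s_2$ is the
translation by the difference of the two line bundles of degree $2$ given by
$x$ and $y$.

Let $v(z)$ and $\pi_1(z),\pi_2(z)$ be the translation vector and the periods
for the form $\Omega/dz$. Choose $b_1,b_2\in\R$ so that
$\rho:=v-b_1\pi_1-b_2\pi_2$ vanishes at $z=0$. Then $\rho'(0)$ is a linear
function of $A_1$. It is not the zero function, because we can move one of the
two line bundles while keeping the abstract curve $E$ fixed. The polynomials
$A_1$ with a multiple zero on $E$ span the whole space. We can thus choose
$A_1$ with $\rho'(0)\neq0$ and with a zero of order exactly $2$ at a point
$o\in E$. For generic $A_2$, we have $A_2(o)\neq0$, and the surface is smooth by
Bertini's theorem. We deform it by replacing $A_1$ with $A_1+\lambda A_2$. This
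preserves the equality $\rho(0)=0$.

Set $G:=s_1s_3$, so that $z\circ G=-z-A_1/A_2-\lambda$. Take coordinates
$(t,z)$ with $\Omega=dt\wedge dz$ near $o$ and near $G(o)\in E$, and write
$G=(G_1,G_2)$. The function $G_2(\cdot,z)$ has a non-degenerate critical point
$t_c(z)$, and $G_2(t_c(0),0)=-\lambda$. Subtracting from $nv$ the period whose
coefficients are the integer parts of $nb_1$ and $nb_2$, we can write
\[
(s_1s_2)^n(t,z)=(t+\rho_n(z),z),\qquad\rho_n=n\rho+O(1),
\]
from the second chart to the first, whenever the right hand side is in the
chart. Here $\rho_n$ is holomorphic in $(z,\lambda)$.

Let $z_n(\lambda)=O(1/n)$ solve $G_1(t_c(z),z)+\rho_n(z)=t_c(z)$. Hurwitz's
theorem gives $\lambda_n\to0$ such that $G_2(t_c(z_n),z_n)=z_n+c/n^2$. In the
coordinates $t=t_c(z_n)+s/n$ and $z=z_n+r/n^2$, the maps $(s_1s_2)^nG$ converge
to
\[
(s,r)\mapsto\big(a_3s+\rho'(0)r',\ r'\big),
\qquad r':=c+a_1s^2+a_2r,
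\]
with $a_1\neq0$ and $a_2a_3=1$. This is a quadratic H\'enon map of Jacobian
$1$. For a suitable $c$ and a large $n$, Theorem \ref{t:local} therefore
applies on all the $(2,2,2)$-surfaces close to the one with parameter
$\lambda_n$.
\end{proof}

\end{document}
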